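\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{H\"older and $L^p$ estimates from Gromov hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
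Consider a smoothly bounded pseudoconvex domain whose complete K\"ahler-Einstein metric is Gromov hyperbolic, and whose boundary distance varies by a bounded factor on the unit balls of that metric. We prove that the canonical solution of the $\db$-equation satisfies a H\"older estimate, that the Bergman kernel satisfies the Calder\'on-Zygmund size estimate, and that the Bergman projection is bounded on $L^p$ for $1<p<\infty$ and is of weak type $(1,1)$. Nothing is assumed about the structure of the Levi form or about sectional curvature. We also prove H\"older estimates on every bounded convex domain with Gromov hyperbolic K\"ahler-Einstein metric, without boundary regularity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We say that a \emph{H\"older estimate of order $\alpha>0$ holds} on a bounded pseudoconvex domain $\Omega\subset\Cb^d$ if there is $C>0$ such that every $\db$-closed $(0,1)$-form $f$ with bounded coefficients can be written as $f=\db u$ with
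\begin{equation}\label{eq:holder}
\norm{u}_{C^\alpha(\Omega)}\leq C\norm{f}_{L^\infty(\Omega)}.
\end{equation}
The \emph{Bergman projection} $P$ is the orthogonal projection of $L^2(\Omega)$ onto the subspace of holomorphic functions. The \emph{canonical solution} of $\db u=f$ is the one with $Pu=0$.

Two basic problems are to decide when \eqref{eq:holder} holds and when $P$ is bounded on $L^p$. They have been solved affirmatively one class of domains at a time: strongly pseudoconvex domains \cite{GL,H,PS}, domains of finite type in $\Cb^2$ \cite{FK,NRSW}, and smooth convex domains of finite type \cite{Cu,DFF,M,MS}. There are further results under structural hypotheses on the Levi form or on its extremal bases \cite{CD,FKM,Ko}. For $L^2$-Sobolev estimates there is a single criterion, namely finite type \cite{C87}. That criterion does not govern the pointwise theory: Du \cite{Du} recently showed that even bounded solvability of $\db$ can fail on pseudoconvex domains of finite type.

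This paper gives a sufficient condition in terms of coarse geometry. Let $g$ be the complete K\"ahler-Einstein metric of $\Omega$ \cite{CY80,MY}, let $d_\Omega$ be its distance, and let $\delta$ be the Euclidean distance to $\partial\Omega$. Zimmer \cite{Z22} proved that a bounded convex domain satisfies a subelliptic estimate when $(\Omega,d_\Omega)$ is Gromov hyperbolic, and he proposed looking for other analytic consequences of hyperbolicity. Sarkar \cite{Sa} extended this theorem to Lipschitz $\Cb$-convex domains, using the Kobayashi distance. Our first result passes from $L^2$ estimates to pointwise ones and retains only the following trace of convexity.

\begin{definition}
$\Omega$ satisfies the \emph{Harnack condition} if there is $L>1$ such that $\delta(z)\leq L\delta(w)$ whenever $d_\Omega(z,w)\leq1$.
\end{definition}

\begin{theorem}\label{thm:main}(see Sections~\ref{sec:bergman} and~\ref{sec:holder})
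Suppose $\Omega\subset\Cb^d$ is a bounded pseudoconvex domain with $C^\infty$ boundary which satisfies the Harnack condition. If $(\Omega,d_\Omega)$ is Gromov hyperbolic, then:
\begin{enumerate}
\item the canonical solution satisfies \eqref{eq:holder} for some $\alpha>0$,
\item $P$ is bounded on $L^p(\Omega)$ for all $1<p<\infty$ and is of weak type $(1,1)$.
\end{enumerate}
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item Both hypotheses hold on strongly pseudoconvex domains, on finite type domains in $\Cb^2$, and on $\Cb$-convex domains of finite type, see Section~\ref{sec:examples}. So these classes are covered by one argument.
\item The Harnack condition is automatic for convex domains and for domains defined by sums of squares, see Proposition~\ref{prop:harnack}. We have not been able to decide whether it follows from Gromov hyperbolicity in general.
\item We do not claim a converse.
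\end{enumerate}
\end{remark}

\begin{corollary}\label{cor:squares}
Suppose $f_1,\dots,f_N$ are holomorphic near $\overline\Omega$ and $\sum\abs{f_j}^2-1$ is a defining function for $\Omega$. If $(\Omega,d_\Omega)$ is Gromov hyperbolic, then both conclusions of Theorem~\ref{thm:main} hold.
\end{corollary}

Part (2) of Theorem~\ref{thm:main} comes from a kernel estimate, in which the role of the usual nonisotropic pseudodistance is played by
\[
r(z,w):=\sup\{\delta(y): y\text{ lies on a $d_\Omega$-geodesic from $z$ to $w$}\}.
\]
Let $\mu$ denote Lebesgue measure.

\begin{theorem}\label{thm:kernel}(see Section~\ref{sec:bergman})
Under the hypotheses of Theorem~\ref{thm:main}, the Bergman kernel satisfies
\[
\abs{K(z,w)}\leq\frac{C}{\mu\{x\in\Omega: r(z,x)\leq r(z,w)\}}.
\]
\end{theorem}

For convex domains, which are the setting of \cite{Z22}, we need neither smoothness nor any extra hypothesis.

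\begin{theorem}\label{thm:convex}(see Section~\ref{sec:convex})
If $\Omega\subset\Cb^d$ is a bounded convex domain and $(\Omega,d_\Omega)$ is Gromov hyperbolic, then a H\"older estimate holds on $\Omega$.
\end{theorem}

In both settings the order of the estimate is determined by the growth of $g$.

\begin{theorem}\label{thm:order}
Under the hypotheses of Theorem~\ref{thm:main} or of Theorem~\ref{thm:convex}, there are $\epsilon\in(0,1]$ and $c>0$ such that
\begin{equation}\label{eq:growth}
\abs{v}_g\geq c\,\delta(z)^{-\epsilon}\abs{v}\quad\text{for all }z\in\Omega,\ v\in T_z\Omega.
\end{equation}
For any such $\epsilon$, the H\"older estimates in these theorems hold for every $\alpha<\epsilon$.
\end{theorem}

On a smooth convex domain of type $m$ one can take $\epsilon=1/m$, which is the optimal H\"older order. The endpoint $\alpha=1/m$ is known there \cite{Cu,DFF}, and our method does not reach it.

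\subsection{Outline of the paper}
Section~\ref{sec:background} collects consequences of the Ricci curvature bound and a weighted $L^2$ estimate. Sections~\ref{sec:harnack} and~\ref{sec:tents} are geometric. Their main result is that hyperbolicity forces the K\"ahler-Einstein potential to have bounded gradient. Section~\ref{sec:outline} discusses prior work and outlines the analysis, which occupies Sections~\ref{sec:decay} through~\ref{sec:convex}. Section~\ref{sec:examples} contains examples.

\part{Preliminaries}

\section{Background material}\label{sec:background}

\subsection{Notation}
Throughout, $\Omega$ is a bounded domain which is either convex, or pseudoconvex with $C^\infty$ boundary.
\begin{enumerate}
\item $\Bb(z,\rho)$ is a Euclidean ball and $B(z,R)$ is a ball for $d_\Omega$.
\item $\ip{\cdot,\cdot}$ and $\norm{\cdot}$ refer to $L^2(\Omega,\mu)$, $\norm{\cdot}_E$ is the norm of $L^2(E,\mu)$, and $W^k$ is the $L^2$-Sobolev space of order $k$ on $\Omega$.
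\item We write $g=(F_{j\bar k})$, where $\det(F_{j\bar k})=e^F$. The volume of $g$ is $\Vol=e^F\mu$, and $\Delta=\sum F^{j\bar k}\partial_j\db_k$. Thus $\Delta F=d$.
\item $\abs{\cdot}_g$ is the norm defined by $g$ on vectors and forms, and $\abs{\cdot}$ is the Euclidean norm.
\item Constants in $\lesssim$ and $\asymp$ may depend on $\Omega$ and on fixed exponents and integers, but not on points, scales or functions.
\end{enumerate}
For thin triangles and the Morse lemma we refer to \cite[Chapter III.H]{BH}.

Given a bounded $(0,1)$-form $f$ on a bounded open set, extend it by zero and let $Nf$ be the Newtonian potential solving $\sum\partial_j\db_j(Nf)=\sum\partial_jf_j$. Then $Nf$ is locally in $W^{1,p}$ for all $p<\infty$, hence in $C^\sigma$ for all $\sigma<1$, with bounds in terms of $\sup\abs f$. If $\db U=f$, then $U-Nf$ is harmonic for the Euclidean metric. In particular, if $\db U$ is bounded on $\Bb(z,\rho)$ and $z'\in\Bb(z,\rho/2)$, then
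\begin{equation}\label{eq:interior}
\abs{U(z)-U(z')}\lesssim\frac{\abs{z-z'}}{\rho^{2d+1}}\int_{\Bb(z,\rho)}\abs U d\mu+\abs{z-z'}^\sigma\rho^{1-\sigma}\sup_{\Bb(z,\rho)}|\db U|.
\end{equation}

\subsection{Consequences of the Ricci bound}
We use the following standard facts. Their constants depend only on $d$ and on $R$ where indicated.
\begin{enumerate}
\item[(R1)] (Comparison) $\Vol B(x,R)\leq Ce^{CR}\Vol B(x,1)$. If $\varrho=d_\Omega(x,\cdot)$, then $\Delta\varrho\leq C(1+1/\varrho)$ in the barrier sense.
\item[(R2)] (Cheng-Yau \cite{CY75}) A positive harmonic function $h$ on $B(x,2R)$ satisfies $\abs{\nabla\log h}\leq C_R$ on $B(x,R)$. The same is true on $\Omega\times\Cb$.
\item[(R3)] If $|\db U|_g$ is bounded on $B(x,1)$, then
\[
\abs{U(x)}\leq C\Big(\frac1{\Vol B(x,1)}\int_{B(x,1)}\abs U^2d\Vol\Big)^{1/2}+C\sup_{B(x,1)}|\db U|_g.
\]
\end{enumerate}
In (R3), $\Delta U=-\db^*\db U$ is the divergence of a bounded vector field. So the estimate is Moser's local boundedness theorem, run with the local Sobolev inequality of Saloff-Coste \cite{SC}.

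\begin{lemma}\label{lem:osc}
For each $R>0$ there are $\theta<1$ and $C$ such that if $u$ is real and $\Delta u=a$ is constant, then
\[
\osc_{B(x,R)}u\leq\theta\osc_{B(x,2R)}u+C\abs a\quad\text{and}\quad\abs{\nabla u}_g(x)\leq C\big(\osc_{B(x,R)}u+\abs a\big).
\]
\end{lemma}

\begin{proof}
The function $\hat u(z,\tau)=u(z)-a\abs\tau^2$ is harmonic on $\Omega\times\Cb$. Apply (R2), and the Harnack inequality it implies, to $\hat u-\inf\hat u$ and $\sup\hat u-\hat u$ on balls centered at $(x,0)$.
\end{proof}

The next lemma is a local form of Yau's Schwarz lemma for volume forms \cite{Y}.

\begin{lemma}\label{lem:schwarz}
There are $C,c>0$ such that if $R\geq2$ and $\Delta u\geq d(e^{u/d}-1)$ on $B(x,R)$, then $u(x)\leq Ce^{-cR}$.
\end{lemma}

\begin{proof}
Let $y\in B(x,R-1)$ and $\varrho=d_\Omega(y,\cdot)$. By (R1), if $C_1$ is large, then $w=C_1-2d\log(1-\varrho^2)$ satisfies $\Delta w\leq d(e^{w/d}-1)$ on $B(y,1)$. The maximum principle gives $u(y)\leq C_1$.

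Now let $\varrho=d_\Omega(x,\cdot)$. For small $c$, the function $w=C_1\cosh(c\varrho)/\cosh(c(R-1))$ satisfies $\Delta w\leq w$. Since $\Delta u\geq u$, we get $u\leq w$ on $B(x,R-1)$.
\end{proof}

If $G$ is any solution of $\det(G_{j\bar k})=e^G$ with positive Hessian, then $u=G-F$ satisfies the differential inequality in Lemma~\ref{lem:schwarz}, by the arithmetic-geometric mean inequality. Taking for $G$ the potential of a large ball shows that $F$ is bounded below.

\subsection{A weighted estimate}
The following is an Agmon type estimate in the spirit of \cite{BC,De}.

\begin{lemma}\label{lem:agmon}
Suppose $\varphi$ is smooth on $\Omega$ and $\Theta=(\varphi_{j\bar k})$ is a complete K\"ahler metric. Let $f$ be a $\db$-closed $(0,1)$-form with $\int\abs f_\Theta^2e^{-\varphi}d\mu<\infty$, and let $u$ be the solution of $\db u=f$ of least norm in $L^2(e^{-\varphi}\mu)$. If $\eta$ is locally Lipschitz and bounded above, and $|\db\eta|_\Theta\leq1/4$, then
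\[
\int\abs u^2e^{\eta-\varphi}d\mu\leq4\int\abs f_\Theta^2e^{\eta-\varphi}d\mu.
\]
\end{lemma}

\begin{proof}
View $u$ and $f$ as forms of type $(d,0)$ and $(d,1)$. In this proof norms and adjoints refer to $\Theta$ and $e^{-\varphi}$. By completeness and the Bochner-Kodaira inequality \cite[Chapter VIII]{Dem}, we have $\norm\zeta^2\leq\|\db\zeta\|^2+\|\db^*\zeta\|^2$ for all $(d,1)$-forms in the domains of $\db$ and $\db^*$. Hence $u=\db^*\zeta$ for some $\zeta$ with $\db\zeta=0$.

Put $w=e^{\eta/2}$, which is bounded and has bounded gradient. Applying the inequality to $w\zeta$ gives $\norm{w\zeta}\leq\norm{wu}+\frac14\norm{w\zeta}$. Also
\[
\norm{wu}^2=\langle\db(w^2u),\zeta\rangle\leq\big(\norm{wf}+\tfrac14\norm{wu}\big)\norm{w\zeta}.
\]
Together these give $\norm{wu}\leq2\norm{wf}$.
\end{proof}

\part{The geometry of the K\"ahler-Einstein metric}

\section{The Harnack condition}\label{sec:harnack}

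\begin{proposition}\label{prop:harnack}
Suppose that for each $\xi\in\partial\Omega$ there is a pluriharmonic function $h_\xi$ on $\Omega$ with $\delta(z)\lesssim h_\xi(z)\lesssim\abs{z-\xi}$, uniformly in $\xi$. Then the Harnack condition holds. In particular it holds for convex domains and for the domains of Corollary~\ref{cor:squares}.
\end{proposition}

\begin{proof}
Let $d_\Omega(z,w)\leq1$ and let $\xi$ be a boundary point closest to $w$. By (R2), $\delta(z)\lesssim h_\xi(z)\lesssim h_\xi(w)\lesssim\delta(w)$. For convex domains take the distance to a supporting real hyperplane. For sums of squares take $h_\xi=1-\operatorname{Re}\sum f_j\overline{f_j(\xi)}$.
\end{proof}

Thus Corollary~\ref{cor:squares} follows from Theorem~\ref{thm:main}. From now through Section~\ref{sec:convex} we assume the Harnack condition. It implies
\begin{equation}\label{eq:harnack}
\delta(w)\geq L^{-d_\Omega(z,w)-1}\delta(z).
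\end{equation}
Holomorphic maps into $\Omega$ are not known to be Lipschitz for $g$, so the next lemma needs an argument.

\begin{lemma}\label{lem:whitney}
If $\abs{z-w}\leq\delta(z)/2$, then $\abs{F(z)-F(w)}\lesssim1$ and $d_\Omega(z,w)\lesssim1$.
\end{lemma}

\begin{proof}
Let $\abs v=\lambda\delta(z)$ with $0<\lambda\leq L^{-3}$, and put $R=\log_L(1/\lambda)-1$. By \eqref{eq:harnack}, translation by $v$ maps $B(z,R)$ into $\Omega$. Lemma~\ref{lem:schwarz}, applied to $F(\cdot+v)-F$, gives $F(z+v)-F(z)\lesssim\lambda^{b}$ for a fixed $b\in(0,1)$. Exchanging the two points and chaining, we obtain
\[
\abs{F(z')-F(z'')}\lesssim\big(\abs{z'-z''}/\delta(z)\big)^{b}\quad\text{for }z',z''\in\Bb(z,3\delta(z)/4).
\]
This proves the first assertion.

Fix a unit vector $e$. The Laplacian of $\tau\mapsto F(z+\tau e)$ is $4\abs e_g^2$. By Jensen's formula, the integral of $\abs e_g^2$ over a disk of radius $\rho$ is $\lesssim(\rho/\delta(z))^b$, provided the doubled disk lies in $\{\abs\tau<3\delta(z)/4\}$. The gradient of $\tau\mapsto d_\Omega(z,z+\tau e)$ is $\lesssim\abs e_g$. So Morrey's Dirichlet growth theorem \cite[Theorem 7.19]{GT} bounds this function on $\{\abs\tau\leq\delta(z)/2\}$.
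\end{proof}

Next we fix an inward flow $z\mapsto z^t$, $0\leq t\leq t_0$. If $\Omega$ is convex, assume $0\in\Omega$ and let $z^t=e^{-t}z$ and $t_0=1$. If $\partial\Omega$ is smooth, use the flow of a smooth vector field equal to $\nabla\delta$ on a collar $\{\delta\leq4t_0\}$, with $t_0$ small. In both cases $\delta(z^t)\asymp\delta(z)+t$. For $t>t_0$ put $z^t=z^{t_0}$, which lies in a fixed compact subset of $\Omega$.

By Lemma~\ref{lem:whitney} and \eqref{eq:harnack}, for $0\leq s\leq t\leq t_0$,
\begin{equation}\label{eq:qg}
\abs{F(z^s)-F(z^t)}\lesssim1+\log\frac{\delta(z)+t}{\delta(z)+s}\asymp1+d_\Omega(z^s,z^t).
\end{equation}
So the flow lines are uniform quasi-geodesics, and $F\lesssim1+\abs{\log\delta}$.

\section{Tents and the K\"ahler-Einstein potential}\label{sec:tents}

From now through Section~\ref{sec:convex} we also assume that $(\Omega,d_\Omega)$ is Gromov hyperbolic. The function $r$ is symmetric and upper semicontinuous, and $\max\{\delta(z),\delta(w)\}\leq r(z,w)\lesssim1$. For $t>\delta(x)$ define the \emph{tent}
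\[
Q(x,t)=\{z\in\Omega:r(x,z)<t\},
\]
which is an open set.

\begin{lemma}\label{lem:r}
There is $A\geq1$ such that:
\begin{enumerate}
\item $r(x,z)\leq A\max\{r(x,y),r(y,z)\}$,
\item $r(z,w)\leq C_R\,\delta(z)$ if $d_\Omega(z,w)\leq R$,
\item $r(z,w)\lesssim\delta(z)+\delta(w)+\abs{z-w}$,
\item $d_\Omega(z^t,w^t)<A$ if $r(z,w)\leq t$,
\item $d_\Omega(z,w)\lesssim1+\log\big(r(z,w)^2/\delta(z)\delta(w)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) follows from \eqref{eq:harnack}, and part (1) from \eqref{eq:harnack} and thin triangles. The Morse lemma and \eqref{eq:qg} give $r(z,z^t)\lesssim\delta(z)+t$.

For (3), let $t$ be a large multiple of the right side. We may assume $t\leq t_0$. Then $\abs{z^t-w^t}\leq\delta(z^t)/2$, so Lemma~\ref{lem:whitney} and parts (1) and (2) give $r(z,w)\lesssim t$.

For (4) we may again assume $t\leq t_0$. By (1), $r(z^t,w^t)\lesssim t$. So the midpoint $y$ of a geodesic from $z^t$ to $w^t$ has $\delta(y)\lesssim t$. Consider a triangle with vertices $z^t$, $w^t$ and a fixed base point. By thinness and the Morse lemma, $y$ is within bounded distance of $z^s$ or $w^s$ for some $s\in[t,t_0]$. Then \eqref{eq:harnack} gives $s\lesssim t$. So $y$ is within bounded distance of an endpoint, which proves (4).

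Part (5) follows from (4) and \eqref{eq:qg}.
\end{proof}

The following proposition is a Koebe distortion theorem for $\Omega$. It rests on the fact that the constant in Lemma~\ref{lem:r}(4) does not depend on $d_\Omega(z,w)$. Hence the flow carries a ball of radius $2A$ into a ball of radius $A$.

\begin{proposition}\label{prop:koebe}
We have $\sup_\Omega\abs{\partial F}_g<\infty$, and \eqref{eq:growth} holds for some $\epsilon\in(0,1]$.
\end{proposition}

\begin{proof}
Choose $\Lambda$ so large that, with $t=\Lambda\delta(z)$, we have $r(z,w)\leq t$ for all $w\in B(z,2A)$, and $\delta(z^t)\geq2\delta(z)$ when $t\leq t_0$. Write $z^+=z^t$, and note that $\delta(z^+)\leq\Lambda'\delta(z)$ for a fixed $\Lambda'$.

Suppose $t\leq t_0$ and $w\in B(z,2A)$. Then $w^t\in B(z^+,A)$. Moreover $\abs{F(w)-F(w^t)}\lesssim1$ by \eqref{eq:qg}, and $\abs{w-w^t}\lesssim\delta(z)$. Write $O_u(z)=\osc_{B(z,A)}u$. If $\ell$ is a real linear function of norm one, then Lemma~\ref{lem:osc} gives
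\[
O_F(z)\leq\theta\,O_F(z^+)+C,\qquad O_\ell(z)\leq\theta\,O_\ell(z^+)+C\delta(z).
\]
Iterating $z\mapsto z^+$, we reach the compact set $\{\Lambda\delta\geq t_0\}$ in finitely many steps. Hence $O_F\lesssim1$, and $O_\ell\lesssim\delta^\epsilon$ for any $\epsilon\in(0,1]$ with $\theta(\Lambda')^\epsilon<1$. By Lemma~\ref{lem:osc}, $\abs{\nabla F}_g\lesssim1$ and $\abs{\nabla\ell}_g\lesssim\delta^\epsilon$. The latter is dual to \eqref{eq:growth}.
\end{proof}

From now on $\epsilon\in(0,1]$ is any exponent for which \eqref{eq:growth} holds. Then $\abs f_g\lesssim\delta^\epsilon\abs f$ for $(0,1)$-forms. With Lemma~\ref{lem:r}(4) we also get
\begin{equation}\label{eq:diam}
\abs{z-w}\lesssim r(z,w)^\epsilon.
\end{equation}

Put $V(x)=\mu(B(x,1))$. Since $F$ is Lipschitz, $\mu$ is comparable to a constant multiple of $\Vol$ on each ball of fixed radius. So (R1) gives $\mu(B(x,R))\leq C_RV(x)$, and $V$ varies by a bounded factor on such balls. Lemma~\ref{lem:whitney} then gives $V\gtrsim\delta^{2d}$, and (R3) becomes
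\begin{equation}\label{eq:mean}
\abs{U(x)}\lesssim V(x)^{-1/2}\norm U_{B(x,1)}+\sup_{B(x,1)}|\db U|_g.
\end{equation}

\begin{corollary}\label{cor:L2}\
\begin{enumerate}
\item If $U\in L^2(\Omega)$ and $\db U\in L^2_{\rm loc}$, then $\norm{U-PU}^2\lesssim\int|\db U|_g^2\,d\mu$.
\item If $\partial\Omega$ is smooth, then $P$ is bounded on $W^k$ for every $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is the Donnelly-Fefferman estimate \cite{DF}. It follows from Lemma~\ref{lem:agmon} with $\varphi=aF$ and $\eta=\min\{aF,j\}$, where $a>0$ is small and $j\to\infty$.

For (2), note that when $a$ is small the bounded function $-e^{-aF}$ has complex Hessian at least $\frac a2e^{-aF}g$. Since $F\lesssim1+\abs{\log\delta}$, after decreasing $a$ this is $\gtrsim\delta^{-\epsilon}$ times the Euclidean metric. By Catlin \cite{C87} and Straube \cite{S97}, a bounded plurisubharmonic function whose Hessian grows like a negative power of $\delta$ yields a subelliptic estimate. On a smoothly bounded pseudoconvex domain, a subelliptic estimate implies that $P$ preserves every $W^k$, see \cite{KN,S10}.
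\end{proof}

Next we regularize $r$, following the uniformization procedure of \cite{BHK}. Fix $\gamma\in(0,1]$ with $A^\gamma\leq\sqrt2$.

\begin{lemma}\label{lem:cutoff}
For each $x\in\Omega$ there is a locally Lipschitz function $r_x\asymp r(x,\cdot)$ with $\abs{\nabla r_x^\gamma}_g\lesssim\delta^\gamma$. Consequently there is $A_1$ such that for every $t>\delta(x)$ there is a locally Lipschitz $\chi:\Omega\to[0,1]$ with
\[
\chi=1\text{ on }Q(x,t),\qquad\supp\chi\subset Q(x,A_1t),\qquad|\db\chi|_g\lesssim(\delta/t)^\gamma.
\]
\end{lemma}

\begin{proof}
Let $r_x(z)^\gamma=\delta(x)^\gamma+\inf\int\delta^\gamma\,ds_g$, where the infimum is over curves from $x$ to $z$. The gradient bound is clear.

For the upper bound put $t=r(x,z)$. Follow the flow lines of $x$ and $z$ up to time $t$ in dyadic steps, and join consecutive points, and also $x^t$ and $z^t$, by geodesics. These have bounded length. Summing a geometric series gives $r_x(z)\lesssim t$.

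For the lower bound, Lemma~\ref{lem:r}(1) and the chain lemma used to construct visual metrics (see \cite[III.H.3]{BH}) give
\[
r(z_0,z_n)^\gamma\leq2\sum_i r(z_{i-1},z_i)^\gamma.
\]
A curve of length at least one can be cut into arcs of length between one and two. On each arc $r(z_{i-1},z_i)^\gamma\lesssim\int\delta^\gamma ds_g$. If a curve of length less than one joins $x$ to $z$, then $r(x,z)\lesssim\delta(x)$. So $r(x,z)\lesssim r_x(z)$.

Finally, take for $\chi$ a piecewise linear function of $r_x^\gamma/t^\gamma$.
\end{proof}

For $t\geq\delta(x)$ put $v(x,t)=V(x^t)$. By \eqref{eq:qg} there is $D$ such that
\begin{equation}\label{eq:doubling}
(s/t)^D\lesssim v(x,t)/v(x,s)\lesssim(t/s)^D\quad\text{for }\delta(x)\leq s\leq t.
\end{equation}
Also $v(x,\delta(x))\asymp V(x)$, and Lemma~\ref{lem:r}(4) gives $v(x,t)\asymp v(y,t)$ when $r(x,y)\leq t$.

\begin{lemma}\label{lem:volume}
Suppose $\partial\Omega$ is smooth. If $s\leq t\lesssim1$, then
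\[
\mu\big(Q(x,t)\cap\{\delta<s\}\big)\lesssim(s/t)\,v(x,t).
\]
In particular $\mu(Q(x,t))\lesssim v(x,t)$. The reverse inequality holds when $t/\delta(x)$ exceeds a fixed constant.
\end{lemma}

\begin{proof}
We may assume $t\leq t_0$. Let $E\subset\partial\Omega$ be the nearest point projection of $Q(x,t)$. The left side is $\lesssim s\operatorname{area}(E)$. By Lemma~\ref{lem:r}(4) and \eqref{eq:qg}, the points lying over $E$ at depth between $2t$ and $3t$ are within bounded distance of $x^t$. So $t\operatorname{area}(E)\lesssim v(x,t)$. For the last assertion, $Q(x,t)$ contains $B(x^{t/C},1)$ when $C$ is large and $t\geq C\delta(x)$.
\end{proof}

\part{Pointwise estimates}

\section{Prior work and the outline of the proofs}\label{sec:outline}

Kernel estimates on domains of finite type are usually proved by scaling, see \cite{M,NRSW}. One maps a polydisk adapted to a boundary point and a scale onto the unit polydisk, and applies subelliptic estimates uniformly to the rescaled domains. This requires a compact family of smooth local models. Our hypotheses do not supply one, since the only curvature information about $g$ is its Ricci tensor.

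Potentials with bounded gradient were used for the $\db$-Neumann problem by Zimmer \cite{Z21}, under a bounded geometry hypothesis, and by Sarkar \cite{Sa} on $\Cb$-convex domains. Here the gradient bound comes from hyperbolicity. We replace scaling by the following steps.
\begin{enumerate}
\item At depth $s$, the cutoff function of a tent of size $R$ has gradient $\lesssim(s/R)^\gamma$. In Section~\ref{sec:decay} we iterate this small gain. Combined with the global Sobolev regularity of $P$, it gives decay of arbitrarily high order, uniformly over all scales.
\item In Section~\ref{sec:bergman} we expand $K$ along normal lines in both variables and sum the resulting estimates.
\item In Section~\ref{sec:holder} the same iteration gives the H\"older estimate.
\item Without smoothness, Corollary~\ref{cor:L2}(2) is not available. In Section~\ref{sec:convex} we use a large power of $\delta$ as a weight instead.
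\end{enumerate}

\section{Decay away from a tent}\label{sec:decay}

In this section and the next two, $\partial\Omega$ is smooth.

\begin{definition}
Let $t>\delta(y)$. A \emph{molecule of order $k$ at $(y,t)$} is a function $b$ which vanishes outside $Q(y,t)$ and satisfies $\norm b\leq1$ and
\[
\abs{\ip{h,b}}\leq t^k\norm h_{W^k}\quad\text{for all }h\in W^k.
\]
\end{definition}

\begin{lemma}\label{lem:vertical}
If $b$ is such a molecule and $s\geq t$, then $\norm{Pb}_{\{\delta\geq s\}}\lesssim(t/s)^k$.
\end{lemma}

\begin{proof}
Let $\psi\in L^2$ vanish outside $\{\delta\geq s\}$. By the mean value property, $P\psi$ is unchanged if $\psi$ is convolved with a radial mollifier of radius $s/2$. So Corollary~\ref{cor:L2}(2) gives $\norm{P\psi}_{W^k}\lesssim s^{-k}\norm\psi$. Hence $\abs{\ip{\psi,Pb}}=\abs{\ip{P\psi,b}}\lesssim(t/s)^k\norm\psi$.
\end{proof}

Given $y$ and $R>\delta(y)$, put $Q_j=Q(y,A_2^jR)$ and let $\chi_j$ be the cutoff function of $Q_j$ from Lemma~\ref{lem:cutoff}. Using Lemma~\ref{lem:r}(1) and (3), we fix $A_2$ so large that
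\begin{equation}\label{eq:nested}
z\in\supp\chi_j,\quad z'\in\Omega,\quad\abs{z-z'}\leq\delta(z)/2+2R\quad\Longrightarrow\quad z'\in Q_{j+1}.
\end{equation}

\begin{lemma}\label{lem:iteration}
For all $k,n\geq1$ there is $R_*>0$ with the following property. Let $b$ be a molecule of order $k$ at $(y,t)$, and let $t\leq s\leq R\leq R_*$. Suppose $U\in L^2(\Omega)$, $PU=0$, and $|\db U|\leq\beta$ on $Q_n$. Put $E=\beta R^\epsilon\mu(Q_n)^{1/2}$. Then there is $U_0\in L^2(\Omega)$ such that
\begin{enumerate}
\item $|\db U_0|\lesssim\beta$ on $Q_0$,
\item $\norm{U_0}\lesssim(s/R)^{\gamma n}\norm U+E$,
\item $\abs{\ip{U-U_0,b}}\lesssim(\norm U+E)\big(\norm{Pb}_{\Omega\setminus Q_0}+(t/s)^k\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be the inward unit normal at the boundary point closest to $y$. By \eqref{eq:diam}, if $R_*$ is small, then $z+sv\in\Omega$ for all $z\in Q_n$ and $\abs{v-\nu}\leq1/2$. Let $\psi\geq0$ be a translate of a fixed smooth function, supported in $\Bb(\nu,1/2)$, with integral one. Extending functions by zero, define
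\[
\mathcal MW(z)=\int W(z+sv)\psi(v)\,d\mu(v),\qquad S=I-\mathcal M.
\]
Then $\norm{\mathcal MW}\leq\norm W$ and $\norm{\mathcal MW}_{W^k}\lesssim s^{-k}\norm W$. Further, $S$ commutes with $\db$ on $Q_n$. Put $U_n=U$ and
\[
U_j=(I-P)(\chi_jSU_{j+1}),\qquad j=n-1,\dots,0.
\]
On $Q_j$ we have $\db U_j=S\db U_{j+1}$. So \eqref{eq:nested} and induction give $|\db U_j|\leq2^{n-j}\beta$ on $Q_j$. This proves (1).

To prove (2) we use Corollary~\ref{cor:L2}(1) and
\[
\db(\chi_jSU_{j+1})=\chi_jS\db U_{j+1}+(SU_{j+1})\db\chi_j.
\]
The first term has $g$-norm $\lesssim\beta R^\epsilon$ and is supported in $Q_n$. Where $\delta\leq8s$, the second term has $g$-norm $\lesssim(s/R)^\gamma\abs{SU_{j+1}}$. At a point $z\in\supp\chi_j$ with $\delta(z)>8s$, \eqref{eq:interior} and \eqref{eq:nested} give
\[
\abs{SU_{j+1}(z)}\lesssim\frac s{\delta(z)}\,\mathcal A(z)+\beta\delta(z),
\]
where $\mathcal A(z)$ is the mean of $\abs{U_{j+1}}$ over $\Bb(z,\delta(z)/2)$. We have $\norm{\mathcal A}\lesssim\norm{U_{j+1}}$, and $(\delta/R)^\gamma(s/\delta)\leq(s/R)^\gamma$ when $\delta\geq s$. Therefore
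\[
\norm{U_j}\lesssim(s/R)^\gamma\norm{U_{j+1}}+E.
\]
This proves (2), and shows that $\norm{U_j}\lesssim\norm U+E$ for all $j$.

For (3), put $W=\mathcal MU_{j+1}$. Both $U_j$ and $U_{j+1}$ are orthogonal to holomorphic functions, and so is $b-Pb$. Hence
\begin{align*}
\ip{U_{j+1}-U_j,b}&=\ip{U_{j+1}-\chi_jSU_{j+1},\,b-Pb}\\
&=\ip{(1-\chi_j)(U_{j+1}-W),\,b-Pb}+\ip{W-PW,b}.
\end{align*}
Since $1-\chi_j$ vanishes on $Q_0$ and $b$ vanishes off $Q_0$, the first term is $\lesssim\norm{U_{j+1}}\norm{Pb}_{\Omega\setminus Q_0}$. By Corollary~\ref{cor:L2}(2), the second is $\lesssim t^k\norm W_{W^k}\lesssim(t/s)^k\norm{U_{j+1}}$. Now sum over $j$.
\end{proof}

\begin{proposition}\label{prop:decay}
If $b$ is a molecule of order $k$ at $(y,t)$ and $R\geq t$, then
\[
\norm{Pb}_{\Omega\setminus Q(y,R)}\lesssim(t/R)^{k/4}.
\]
\end{proposition}

\begin{proof}
Put $h=Pb$ and $a(R)=\norm h_{\Omega\setminus Q(y,R)}\leq1$. Fix $n$ with $\gamma n\geq k$. Suppose $t\leq R\leq R_*$, and put $s=\sqrt{tR}$ and $\lambda=t/s=s/R$.

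The function $U=(I-P)(\chi_nh)$ is holomorphic on $Q_n$. To estimate it, apply Corollary~\ref{cor:L2}(1), recall that $\db\chi_n=0$ on $Q_0$, and use Lemma~\ref{lem:vertical} on $\{\delta\geq s\}$. This gives
\[
\norm U\lesssim\lambda^\gamma a(R)+\lambda^k.
\]
Since $\chi_n=1$ wherever $b\neq0$,
\[
a(A_2^{n+1}R)^2\leq\ip{(1-\chi_n)h,Pb}=\ip{h-P(\chi_nh),b}=\ip{U,b}.
\]
Lemma~\ref{lem:iteration} with $\beta=0$ gives $\abs{\ip{U,b}}\lesssim\norm U(a(R)+\lambda^k)$. So
\[
a(A_2^{n+1}R)^2\lesssim\lambda^\gamma a(R)^2+\lambda^k.
\]
Applying this $n$ times, we find a constant $C$ with $a(CR)^2\lesssim(t/R)^{k/2}$ whenever $t\leq R\leq R_*/C$. The remaining values of $t$ and $R$ follow because $a\leq1$, $a$ is non-increasing, and $r$ is bounded.
\end{proof}

\section{The Bergman projection}\label{sec:bergman}

\subsection{Proof of Theorem~\ref{thm:kernel}}
Fix $k\geq4(D+1)$. For $y$ in the collar, let $\nu=\nabla\delta(y)$ and $\Lambda_y^jh=\delta(y)^j\partial_\nu^jh(y)$ for $0\leq j\leq k$. For other $y$ we only use $\Lambda^0_yh=h(y)$.

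By \eqref{eq:mean}, there is $b_0$ vanishing outside $B(y,1)$ with $\norm{b_0}\lesssim V(y)^{-1/2}$ and $\ip{h,b_0}=h(y)$ for all holomorphic $h$. Let $\phi$ be a radial mollifier whose radius is a small multiple of $\delta(y)$, and put
\[
b_y^j=(-\delta(y)\partial_\nu)^j(b_0*\phi).
\]
Then $\ip{h,b_y^j}=\Lambda_y^jh$ for holomorphic $h$. The function $b_y^j$ is supported in a ball $B(y,C)$, and $\|b_y^j\|\lesssim V(y)^{-1/2}$. Integrating by parts shows that $cV(y)^{1/2}b_y^k$ is a molecule of order $k$ at $(y,C\delta(y))$, for suitable constants $c$ and $C$.

Fix $z,w\in\Omega$, and put $r=r(z,w)$ and $\rho=\min\{r,t_0\}\asymp r$. If $\delta(z)\leq t_0$, then Taylor's formula along the normal line gives
\[
h(z)=\sum_{j<k}c_j\Lambda^j_{z^\rho}h+\int_0^\rho c(\tau)\,\Lambda^k_{z^\tau}h\,\frac{d\tau}{\delta(z^\tau)},
\]
with uniformly bounded coefficients. We call the terms of the finite sum \emph{top terms}. If $\delta(z)>t_0$, we use the single top term $h(z)=\Lambda_z^0h$. In either case the top terms are based at depth $\asymp\rho$.

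Apply this expansion to $K$ in both variables. We obtain sums and integrals of expressions $\langle Pb_{y'}^{j'},b_y^j\rangle$, where $y$ is on the flow line of $z$ and $y'$ is on that of $w$. If both factors are top terms, this expression is $\lesssim1/v(z,r)$.

Otherwise, by symmetry, we may assume that $y'$ is not a top term and that $\sigma:=\delta(y')\lesssim\delta(y)$. Then $j'=k$. For $x\in B(y,C)$, Lemma~\ref{lem:r} gives
\[
r\lesssim\max\{r(z,y),r(y,x),r(x,y'),r(y',w)\}\lesssim r(x,y').
\]
So $b_y^j$ vanishes on $Q(y',c\rho)$ for some fixed $c>0$. By Proposition~\ref{prop:decay} and \eqref{eq:doubling},
\[
\big|\langle Pb_{y'}^{k},b_y^j\rangle\big|\lesssim\frac{(\sigma/\rho)^{k/4}}{V(y)^{1/2}V(y')^{1/2}}\lesssim\frac{\sigma/\rho}{v(z,r)}.
\]
(When $\sigma\asymp\rho$ the first inequality is trivial.) The integrals of $\sigma/\rho$ against $d\sigma/\sigma$, and of $\min\{\sigma,\tau\}/\rho$ against $d\sigma\,d\tau/\sigma\tau$, over $0<\sigma,\tau\lesssim\rho$ are uniformly bounded. Hence
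\[
\abs{K(z,w)}\lesssim\mathcal K(z,w):=\frac1{v(z,r(z,w))}.
\]
By Lemma~\ref{lem:volume} this proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:main}(2)}
It suffices to treat the positive operator $T$ with kernel $\mathcal K$. Note that $\mathcal K(z,w)\asymp\mathcal K(w,z)$. For $0<a<1$, Lemma~\ref{lem:volume} gives $\int_{Q(z,t)}\delta^{-a}d\mu\lesssim t^{-a}v(z,t)$. Summing over dyadic $t\geq\delta(z)$ yields $T(\delta^{-a})\lesssim\delta^{-a}$. By Schur's test, $T$ is bounded on $L^p$ for $1<p<\infty$.

The weak type bound is a Calder\'on-Zygmund argument. Let $f\geq0$ and $\lambda>0$. Since $\mu(\Omega)<\infty$, we may assume that $\lambda/\norm f_{L^1}$ is large. Fix $A_3$ such that $B(w,2)\subset Q(w,t)$ and $\mu(Q(w,t))\asymp v(w,t)$ whenever $t\geq A_3\delta(w)$. Call a dyadic $t\geq A_3\delta(w)$ \emph{heavy} for $w$ if $\int_{Q(w,t)}f>\lambda v(w,t)$. Heavy scales are less than $t_0$. If $w$ has one, let $t(w)$ be the largest.

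By the Vitali argument there are disjoint tents $T_i=Q(w_i,t(w_i))$ such that the enlarged tents $T_i^*=Q(w_i,Ct(w_i))$ cover all points having a heavy scale. Then $\sum\mu(T_i)\lesssim\norm f_{L^1}/\lambda$. By maximality, $\int_{T_i^*}f\lesssim\lambda\mu(T_i)$. Partition $\bigcup T_i^*$ into sets $E_i\subset T_i^*$, let $G$ be its complement, and define
\[
\tilde f=\sum_i\Big(\int_{E_i}f\Big)\frac{1_{T_i}}{\mu(T_i)}+\int_Gf(w)\frac{1_{B(w,1)}}{V(w)}\,d\mu(w).
\]
Then $\|\tilde f\|_{L^1}=\norm f_{L^1}$. Also $\tilde f\lesssim\lambda$, because the smallest admissible scale is not heavy at points of $G$.

Let $Z=\bigcup Q(w_i,C't(w_i))$ with $C'$ large. Then $\mu(Z)\lesssim\norm f_{L^1}/\lambda$. For $z\notin Z$, Lemma~\ref{lem:r} shows that $\mathcal K(z,\cdot)$ varies by a bounded factor on each $T_i^*$ and on each unit ball. So $Tf\lesssim T\tilde f$ off $Z$. The $L^2$ bound now gives
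\[
\mu\{Tf>\lambda\}\lesssim\mu(Z)+\lambda^{-2}\|\tilde f\|^2\lesssim\norm f_{L^1}/\lambda.\qed
\]

\section{The canonical solution}\label{sec:holder}

We prove Theorem~\ref{thm:main}(1) for every $\alpha\in(0,\epsilon)$. Choose $\theta\in(0,1/2)$ with
\[
\epsilon(1-2\theta)-\theta D\geq\alpha,
\]
and then integers $k,n$ with $\theta k/2\geq d+1$ and $\theta\gamma n\geq d+1$.

Let $\abs f\leq1$ and let $u$ be the canonical solution, so that $\norm u\lesssim1$. The function $H=u-Nf$ is harmonic for the Euclidean metric, and $Nf$ is bounded in $C^\alpha$. By the Hardy-Littlewood lemma it suffices to show that
\begin{equation}\label{eq:HL}
|\nabla^kH|\lesssim\delta^{\alpha-k}
\end{equation}
near $\partial\Omega$, where the derivatives are Euclidean.

Fix $x$ with $\delta(x)$ small and a real derivative $\partial^I$ of order $k$. Let $\phi$ be a radial mollifier of radius $\delta(x)/2$ centered at $x$, and put $b=\delta(x)^k\partial^I\phi$. Then $\ip{H,b}=\pm\delta(x)^k\partial^IH(x)$. Since $\int b=0$ and $\norm b_{L^1}\lesssim1$, we have $\abs{\ip{Nf,b}}\lesssim\delta(x)^\alpha$. So it remains to bound $\ip{u,b}$.

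For suitable constants $c,C$ and $t=C\delta(x)$, the function $ct^db$ is a molecule of order $k$ at $(x,t)$. Apply Lemma~\ref{lem:iteration} to it, with
\[
U=u,\qquad\beta=1,\qquad s=t^{1-\theta},\qquad R=t^{1-2\theta}.
\]
By part (3) of that lemma and Proposition~\ref{prop:decay},
\[
\abs{\ip{u-U_0,b}}\lesssim t^{-d}\big(t^{\theta k/2}+t^{\theta k}\big)\lesssim t.
\]
By Lemma~\ref{lem:volume} and \eqref{eq:doubling}, $\mu(Q_n)\lesssim t^{-2\theta D}V(x)$. Since $V(x)\gtrsim t^{2d}$, part (2) gives
\[
V(x)^{-1/2}\norm{U_0}\lesssim t^{\theta\gamma n-d}+R^\epsilon t^{-\theta D}\lesssim t^\alpha.
\]
For $y\in\supp b$ we have $V(y)\asymp V(x)$ and $B(y,1)\subset Q_0$. On this ball $|\db U_0|_g\lesssim t^\epsilon$ by part (1). So \eqref{eq:mean} gives $\abs{U_0(y)}\lesssim t^\alpha$. Hence $\abs{\ip{U_0,b}}\lesssim t^\alpha$, which proves \eqref{eq:HL}. \qed

\section{Convex domains}\label{sec:convex}

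In this section $\Omega$ is convex, $0\in\Omega$, and $\partial\Omega$ need not be smooth. We first solve the $\db$-equation for data with rapid growth.

\begin{proposition}\label{prop:weighted}
There is $a_0$ such that, for each $a\geq a_0$, every smooth $\db$-closed $(0,1)$-form $f$ with $\abs f_g\leq\delta^{-a}$ can be written as $f=\db u$ with $\abs u\lesssim\delta^{-a}$.
\end{proposition}

\begin{proof}
For large $C$ the function $(\delta(z)(C-\abs z^2))^{1/2}$ is locally strongly concave on $\Omega$. By Richberg's theorem \cite[Chapter I]{Dem} there is a smooth plurisubharmonic $\varrho<0$ with $\tilde\delta:=\varrho^2\asymp\delta$. Let
\[
\varphi=F-2a\log\tilde\delta,\qquad\Theta=(\varphi_{j\bar k}).
\]
Then $\Theta\geq g$ and $|\db\log\tilde\delta|_\Theta\leq a^{-1/2}$. Since $F$ is bounded below, $\int\abs f_\Theta^2e^{-\varphi}d\mu<\infty$. Let $u$ be the solution of least norm in $L^2(e^{-\varphi}\mu)$.

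Fix $x\in\Omega$ and let $r_x$ be as in Lemma~\ref{lem:cutoff}. For constants $M$ and $\Lambda$ define
\[
\eta=M\log\frac{\tilde\delta(x)\,\tilde\delta}{\max\{\tilde\delta,\,r_x/\Lambda\}^2}.
\]
Then $e^\eta\asymp\big(\delta(x)\delta/r(x,\cdot)^2\big)^M$. So $e^\eta\asymp1$ on $B(x,1)$. By Lemma~\ref{lem:r}(5), $e^\eta\lesssim e^{-cM d_\Omega(x,\cdot)}$, with $c>0$ independent of $M$ and $\Lambda$.

We have $e^{-F}\mu=e^{-2F}\Vol$, and $F$ is Lipschitz. So by (R1) we can fix $M$, independently of $\Lambda$, such that
\[
\int e^{\eta-F}d\mu\lesssim e^{-F(x)}V(x).
\]
Where $r_x>\Lambda\tilde\delta$ we have $\abs{\nabla\log r_x}_g\leq C\Lambda^{-\gamma}$. Hence, almost everywhere,
\[
|\db\eta|_\Theta\leq Ma^{-1/2}+CM\Lambda^{-\gamma}.
\]
Choose $\Lambda$ and $a_0$ so that this is at most $1/4$. Lemma~\ref{lem:agmon} gives
\[
\delta(x)^{2a}e^{-F(x)}\norm u^2_{B(x,1)}\lesssim\int\abs f_g^2\,\delta^{2a}e^{\eta-F}d\mu\lesssim e^{-F(x)}V(x).
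\]
Now apply \eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Fix $\alpha\in(0,\epsilon)$ and an integer $k\geq a_0+1$. Let $f$ be $\db$-closed with $\abs f\leq1$. Since $Nf$ is bounded in $C^\alpha$, it suffices to solve the equation for $f'=f-\db Nf$. This form is closed and satisfies $\sum\partial_jf'_j=0$, so its coefficients are harmonic. They are bounded in $L^p$ for every $p<\infty$. Hence $|\nabla^jf'|\lesssim\delta^{\alpha-\epsilon-j}$ for $j\leq k$.

Let $\Phi_t(z)=e^{-t}z$ and $f_t=\Phi_t^*f'$, and put $h=\partial_t^kf_t|_{t=0}$. Then $h$ is $\db$-closed, $\partial_t^kf_t=\Phi_t^*h$, and
\[
\abs h\lesssim\delta^{\alpha-\epsilon-k},\qquad\abs h_g\lesssim\delta^{\alpha-k}.
\]
By Proposition~\ref{prop:weighted}, $h=\db w$ with $\abs w\lesssim\delta^{\alpha-k}$. Taylor's formula gives
\[
f'=\sum_{j<k}\frac{(-1)^j}{j!}\partial_t^jf_t\Big|_{t=1}+\frac{(-1)^k}{(k-1)!}\,\db u,\qquad u=\int_0^1t^{k-1}\,w\circ\Phi_t\,dt.
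\]
The finite sum is a bounded closed form on $2\Omega$. By H\"ormander's theorem on $2\Omega$ and \eqref{eq:interior}, it has a solution which is bounded in $C^\alpha(\Omega)$.

It remains to estimate $u$. Since $\delta\circ\Phi_t\gtrsim t$, we have $\abs u\lesssim\int_0^1t^{\alpha-1}dt\lesssim1$. Fix $\sigma\in(\alpha,1)$, let $z,z'\in\Omega$, and put $\rho=\abs{z-z'}$. When $t\geq C\rho$, with $C$ large, \eqref{eq:interior} gives
\[
\abs{w(\Phi_tz)-w(\Phi_tz')}\lesssim(\rho/t)^\sigma t^{\alpha-k}.
\]
Therefore
\[
\abs{u(z)-u(z')}\lesssim\int_0^{C\rho}t^{\alpha-1}dt+\rho^\sigma\int_{C\rho}^\infty t^{\alpha-\sigma-1}dt\lesssim\rho^\alpha.\qedhere
\]
\end{proof}

Theorem~\ref{thm:order} follows from Proposition~\ref{prop:koebe}, Section~\ref{sec:holder}, and the proof just given.

\part{Examples}

\section{Domains satisfying the hypotheses}\label{sec:examples}

\begin{example}[The classical cases]
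Let $\Omega$ be smoothly bounded and either strongly pseudoconvex, or of finite type in $\Cb^2$, or $\Cb$-convex of finite type. Then each point near the boundary is the center of an embedded polydisk whose metric at that point is comparable to the Carath\'eodory metric, and this metric is $\gtrsim\abs{\partial\delta(v)}/\delta$, see \cite{C89,Gr,NPZ}.

By (R2), $g$ dominates a multiple of the Carath\'eodory metric, which gives the Harnack condition. By the Schwarz lemma for volume forms, the determinant of $g$ is at most a multiple of that of the polydisk metric. So $g$ is bi-Lipschitz to the polydisk metric, and hence to the Kobayashi metric. The latter is Gromov hyperbolic by \cite{BB,Fi,Sa,Z16}. Thus Theorem~\ref{thm:main} applies.
\end{example}

\begin{example}[Non-smooth convex domains]
Let $\Omega$ be a bounded convex domain, and let $\delta(z;v)$ be the distance from $z$ to $\partial\Omega$ within the complex line $z+\Cb v$. Then $\abs v_g\asymp\abs v/\delta(z;v)$ by \cite{Fr}. So if $(\Omega,d_\Omega)$ is Gromov hyperbolic and $\delta(z;v)\lesssim\delta(z)^{1/m}$, then H\"older estimates of every order less than $1/m$ hold. Combining this with the examples in \cite{Z22}, we obtain:
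\begin{enumerate}
\item H\"older estimates on every bounded convex domain with quasi-symmetric boundary, including domains whose boundary curvature is concentrated on a set of measure zero,
\item H\"older estimates of every order less than $1/2$ on certain convex domains with $C^2$ boundary which are not strongly pseudoconvex.
\end{enumerate}
\end{example}

\end{document}
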